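\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Linear relations between multizeta values in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all linear relations between Thakur's multizeta values for an
arbitrary curve over $\F_q$ with a rational point at infinity. They are
generated by finitely many relations, and the dimensions of the spaces of
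given weight satisfy a linear recurrence. This analog of Zagier's dimension
conjecture was known only in genus zero. For one elliptic curve we compute the
dimensions in all weights.
\end{abstract}

\maketitle

\section{Introduction}

Zagier \cite{Z} conjectured that the dimensions of the spaces spanned by
Euler's multizeta values of given weight have generating series
$1/(1-T^2-T^3)$. The conjecture is open, but its analog for Thakur's multizeta
values over $\F_q[\theta]$ is now a theorem \cite{ND, CCM, IKLNP}.

Thakur's definition applies to any curve over $\F_q$ with a rational point at
infinity. As far as we know, no dimension formula and no complete set of
relations has been given for any curve of positive genus. The proofs in genus
zero start from an identity between power sums of two consecutive degrees, and
from the period interpretation of \cite{AT}. Lara Rodr\'iguez and Thakur
\cite{LT20} found a relation on an elliptic curve that comes from no such
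identity, and asked for the mechanism behind the relations in higher genus.

We give a mechanism that accounts for all relations on every curve. The
combinations of partial sums that have a closed form make up a ring $B$. We
show that all partial sums span a free $B$-module, that the limits of its basis
elements remain independent, and that $B$ is finitely generated. It follows
that the generating series of the dimensions is rational.

Section 2 has the definitions. Section 3 reviews earlier work and states the
theorems, and Section 4 comments on their scope. The proofs are in Section 5,
followed by a table of dimensions.

\section{Notation and Basic definitions}

\begin{tabular}{ll}
$q$ & a power of the prime $p$,\\
$X$ & a smooth projective geometrically irreducible curve over $\F_q$,\\
$g$, $K$ & its genus and its function field,\\
$\infty$, $z$ & a point of $X(\F_q)$, and a uniformizer $z\in K$ there,\\
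$A$ & the ring of functions regular outside $\infty$,\\
$K_\infty$ & $\F_q((z))$, with $\deg z=-1$,\\
$\Kb$ & the algebraic closure of $K$ in $\overline{K_\infty}$,\\
$H$ & the Hilbert class field of $A$, embedded in $K_\infty$,\\
$A_{d+}$ & $\{a\in A \text{ with leading term } z^{-d}\}$, the monics of degree $d$,\\
$A_{<d}$ & $\{a\in A:\deg a<d\}$,\\
$\tau$ & the $q$-th power map, so that $\tau c=c^q\tau$,\\
$W(T)$ & $\sum_w(\dim_KW_w)T^w$, for a graded space $W$.
\end{tabular}

\medskip
For $d\in\Z$ and a tuple $\bs=(s_1,\dots,s_r)$ of positive integers, of weight
$\sum s_i$, put
\[
S_d(s)=\sum_{a\in A_{d+}}a^{-s},\qquad
S_{<d}(\bs)=\sum_{d>d_1>\dots>d_r}S_{d_1}(s_1)\cdots S_{d_r}(s_r).
\]
The multizeta value $\zeta(\bs)$ is the limit of $S_{<d}(\bs)$ as
$d\to\infty$ \cite[\S5.10]{T04}. The empty tuple gives $1$. Let $\cZ_w$ be the
$K$-span of the $\zeta(\bs)$ of weight $w$, and $\cT_w$ the $K$-span of the
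corresponding sequences $d\mapsto S_{<d}(\bs)$. Define sequences $x$ and
$\alpha_j$ by
\[
x(d)=S_d(1),\qquad
e_d(Z)=Z\prod_{0\ne a\in A_{<d}}\Bigl(1-\frac Za\Bigr)
=\sum_{j\ge0}\alpha_j(d)Z^{q^j}.
\]
Put $(\sigma f)(d)=f(d+1)$ and $\Delta=\sigma-1$. If $f$ vanishes for $d<0$,
put $(\Sigma f)(d)=\sum_{k<d}f(k)$. Two sequences have the same \emph{germ} if
they agree for large $d$. By Lemmas \ref{span} and \ref{reduce}, the spaces
$\cT_w$ form a graded ring $\cT$, and the spaces
$\cT[x]_w=\sum_kx^k\cT_{w-k}$ form a graded ring $\cT[x]$ that embeds in the
ring of germs.

For $m\in\Z$, let $L_m$ be the field of quotients of germs of the form
\begin{equation}\label{Ffun}
d\longmapsto \sum_{i=1}^n a_i\,b_i^{\,q^{d-m}},\qquad a_i\in\Kb,\ b_i\in H
\end{equation}
(see \S\ref{closed}), and let $L=\bigcup_mL_m$. These are essentially the
$F$-functions of \cite{T92, LT20}. A \emph{closed form} of weight $w$ is a germ
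in $\cF_w=Lx^w$. We use three graded $K$-algebras:
\[
B_w=\cT_w\cap\cF_w,\qquad C=B[x],\qquad
P_w=\{\lim_{d\to\infty}b(d): b\in B_w\}.
\]

\section{Old and new results on linear relations}

For $A=\F_q[\theta]$, Todd \cite{To} conjectured that
\begin{equation}\label{todd}
\sum_w(\dim_K\cZ_w)T^w=\frac{1-T^q}{1-T-\dots-T^q}.
\end{equation}
Ngo Dac \cite{ND} proved the upper bound. Equality is due to Chang, Chen and
Mishiba \cite{CCM} and to Im, Kim, Le, Ngo Dac and Pham \cite{IKLNP}. See
\cite{IKN} for explicit relations.

For general $A$, the sum shuffle relations hold \cite{T10}, and $\zeta(s)$ is
an algebraic multiple of the $s$-th power of a period when $q-1$ divides $s$
\cite[\S8.18]{G}. Chung, Ngo Dac and Pellarin \cite{CNP} extended this
evaluation to a family of arbitrary depth, as conjectured in \cite{LT20}.
Green and Ngo Dac \cite{GN} found the algebraic relations in depth one on
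elliptic curves, and Matsuzuki \cite{M} proved non-vanishing results.

The next three theorems hold for every $A$.

\begin{theorem}\label{dim}
The algebras $B$ and $C$ are finitely generated of Krull dimension two, and
\begin{align*}
\sum_w(\dim_K\cZ_w)T^w&=\frac{P(T)}{B(T)-T\,C(T)},\\
\sum_w(\dim_{\Kb}\Kb\cZ_w)T^w&=\frac1{(1-T^{q-1})\,(B(T)-T\,C(T))}.
\end{align*}
Both series are rational functions. They are equal if $A$ has class number
one.
\end{theorem}

The next theorem gives a recursion for $B$ and the basis behind these
formulas.

\begin{theorem}\label{basis}
\textup{(1)} For $w\ge1$, we have
$B_w=\{b\in\cF_w:\Delta b\in xC_{w-1}\}$.

For each $w\geq1$, choose a basis of a complement $E_w$ of $\Delta B_w$ in
$xC_{w-1}$, and call its elements letters of weight $w$. For a word
$\eps=(\eps_1,\dots,\eps_r)$ in the letters, with $r\ge0$ and total weight
$|\eps|$, put
\[
I(\eps)(d)=\sum_{d>d_1>\dots>d_r}\eps_1(d_1)\cdots\eps_r(d_r),\qquad
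\zeta[\eps]=\lim_{d\to\infty}I(\eps)(d).
\]

\textup{(2)} The $I(\eps)$ form a basis of $\cT$ over $B$, and of $\cT[x]$
over $C$.

\textup{(3)} The numbers $\zeta(q-1)^n\zeta[\eps]$, $n\geq0$, are linearly
independent over $\Kb$. We have $P_w=0$ unless $w=n(q-1)$, in which case
$K\subset P_w/\zeta(q-1)^n\subset H$. Consequently
\[
\cZ_w=\bigoplus_{|\eps|\le w}P_{w-|\eps|}\,\zeta[\eps].
\]
\end{theorem}

To speak of generators for the relations, let $\bx$ be a sequence of
independent variables $\bx(0),\bx(1),\dots$, with $\bx(d)=0$ for $d<0$. Let
$\cQ$ be the $K$-algebra of quasi-symmetric functions, with basis the sequences
\begin{equation}\label{qsym}
d\longmapsto\sum_{d>d_1>\dots>d_r}\bx(d_1)^{s_1}\cdots\bx(d_r)^{s_r}.
\end{equation}
By Lemma \ref{span}, it has a second basis that specializes to the
$S_{<d}(\bs)$ under $\bx\mapsto x$. So the linear relations between multizeta
values form the kernel of the map $\cQ\to K_\infty$ that specializes and then
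takes the limit.

\begin{theorem}\label{rel}
There are finite sets $\mathcal R\subset\cQ[\bx]$ and $\mathcal R'\subset\cQ$
of homogeneous elements with the following properties.
\begin{enumerate}
\item The kernel of $\cQ[\bx]\to\cT[x]$ is the smallest ideal $\mathfrak a$
that contains $\mathcal R$ and is stable under $f\mapsto\Sigma(\bx f)$.
\item The kernel of $\cQ\to K_\infty$ is generated, as an ideal, by
$\mathfrak a\cap\cQ$ and $\mathcal R'$.
\end{enumerate}
\end{theorem}

We make the series explicit for the main example of \cite{LT20}.

\begin{theorem}\label{ell}
For $A=\F_2[\theta,\eta]/(\eta^2+\eta+\theta^3+\theta+1)$, we have
\[
\sum_w(\dim_K\cZ_w)T^w=\frac{1-T}{1-2T+T^3-2T^4+T^5}.
\]
\end{theorem}

\section{Observations and Questions}

(1) Relations valid at every finite level $d$ exist in every genus. Indeed,
$x,\alpha_1,\alpha_2$ lie in the two-dimensional ring $C$, while their formal
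versions, defined by \eqref{gen} below, are algebraically independent. The
relations in $\mathcal R'$ say that certain closed forms tend to zero. This is
the phenomenon observed in \cite{LT20}, and Theorem \ref{rel} shows that
nothing else happens in the limit.

(2) Lemmas \ref{laurent} and \ref{val} place $B_w/x^w$ in a Riemann--Roch
space, so each step of the recursion in Theorem \ref{basis}(1) is a finite
linear problem. We do not obtain a formula for $B(T)$ and $C(T)$ in terms of
invariants such as $g$ and the class number. Is there one?

(3) The $\zeta[\eps]$ are linear combinations of multizeta values. Is there a
simple basis of individual values, as there is in genus zero?

\section{Proofs}

\subsection{Power sums}
We begin with standard formulas \cite{T92, CNP}. If $\xi\in A_{d+}$, then
$A_{d+}=\xi+A_{<d}$. Comparing roots and taking the logarithmic derivative of
$e_d$ give $x(d)=1/e_d(\xi)$ and
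\begin{equation}\label{gen}
e_{d+1}=(1-x(d)^{q-1}\tau)\,e_d,\qquad
\sum_{s\ge1}S_d(s)Z^{s-1}=\frac{x(d)}{1-x(d)e_d(Z)}.
\end{equation}
These two formulas also hold when $A_{d+}$ is empty. We have
$\deg e_d(\xi)=d+\sum(d-\deg a)$, summed over the nonzero $a\in A_{<d}$. Hence
the nonzero $x(d)$ have strictly decreasing degrees, starting from $x(0)=1$,
and
\begin{equation}\label{size}
\deg x(d)-\deg x(d+1)=q^{d+1-g}\qquad(d\ge2g).
\end{equation}
In particular $\alpha_1=-\Sigma(x^{q-1})$ tends to $-\zeta(q-1)\ne0$, and the
germ $u=\alpha_1/x^{q-1}$ is unbounded. So $u$ is transcendental over $\Kb$.

\begin{lemma}\label{span}
The space $\cT_w$ is the image of $\cQ_w$ under $\bx\mapsto x$. Moreover
$\alpha_j\in\cT_{q^j-1}$, and for $w\ge1$ the maps $\Delta$ and $\Sigma$ are
inverse bijections between $\cT_w$ and $x\cT[x]_{w-1}$.
\end{lemma}

\begin{proof}
Use \eqref{gen} to define formal versions of $\alpha_j$, $S_d(s)$ and
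$S_{<d}(\bs)$. From \eqref{qsym} we have
$\cQ_w=\Sigma(\bx\cQ[\bx]_{w-1})$. Thus
$\alpha_j=-\Sigma(\bx^{q-1}\alpha_{j-1}^q)$ lies in $\cQ_{q^j-1}$, and
$d\mapsto S_d(s)$ lies in $\bx^s+\sum_{0<k<s}\bx^k\cQ_{s-k}$. By this
triangularity, the products of the $S_d(s)$ with $\cQ_{w-s}$ span
$\bx\cQ[\bx]_{w-1}$. By induction on $w$, the $2^{w-1}$ formal sums
$S_{<d}(\bs)$ of weight $w$ span $\cQ_w$, so they form a basis. Now specialize.
\end{proof}

\begin{lemma}\label{reduce}
Let $f_w\in\Kb\,\cT[x]_w$ for $0\le w\le W$. If $\sum_w f_w(d)=0$ for all
large $d$, then $f_w(d)=0$ for every $w$ and every $d\in\Z$.
\end{lemma}

\begin{proof}
Using a $K$-basis of $\Kb$, we may assume $f_w\in\cT[x]_w$. Let
$\varpi\in A_{n+}$ generate a prime ideal. There are infinitely many such
$\varpi$, by Chebotarev's theorem. For $k<n$, the multiples of $\varpi$ in
$A_{(n+k)+}$ are the $\varpi a$ with $a\in A_{k+}$, and these $a$ are prime to
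$\varpi$. So $\varpi^sS_{n+k}(s)\equiv S_k(s)\bmod\varpi$. For fixed $d$ and
large $n$, this gives $\varpi^wf_w(n+d)\equiv f_w(d)$. Multiplying
$\sum f_w(n+d)=0$ by $\varpi^W$ gives $f_W(d)\equiv0$ for infinitely many
$\varpi$. Hence $f_W=0$, and we finish by induction on $W$.
\end{proof}

\subsection{Closed forms}\label{closed}
Put $Z_m(d)=z^{q^{d-m}}$. For a finite extension $k$ of $K$, let $\cO_{k,m}$
consist of the germs $\varphi(Z_m)$, where $\varphi\in k((Z))$ converges on a
punctured disc around $0$. A nonzero $\varphi$ has no zeros in a small
punctured disc, so $\cO_{k,m}$ is a field. Let $\cO$ be the union of these
fields.

An element $b=b(z)$ of $H\subset\F_q((z))$ satisfies
$b^{q^{d-m}}=b(Z_m(d))$, and the map
$\Kb\otimes_{\F_q}\F_q((Z))\to\Kb((Z))$ is injective. So $L_m$ is a subfield
of $\cO$, and $L_0=\Kb(Y)$, where $Y/\F_q$ is the smooth projective curve with
function field $H$. The field $L$ is the perfect closure of $L_0$, and
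$\sigma$ is an automorphism of $L$ with $\sigma L_m=L_{m-1}$. On $L_0$ it is
the pullback by the Frobenius endomorphism $F$ of $Y$, so
\begin{equation}\label{ordF}
\ord_y(\sigma\varphi)=q\ord_{Fy}(\varphi)\qquad(\varphi\in L,\ y\in Y(\Kb)).
\end{equation}

The quotients of germs \eqref{Ffun} with $a_i\in H$ form a field that spans
$L$ over $\Kb$ and is stable under $\operatorname{Gal}(H/K)$, acting termwise.
By Galois descent, $L$ is spanned by $K$-valued germs of this field. Hence our
linear constructions commute with extension of scalars from $K$ to $\Kb$, and
the series of a $K$-valued element of $L$ has coefficients in $H$.

Formulas of the following kind go back to Thakur \cite{T92} and Anderson
\cite{A}. We prove the version we need.

\begin{lemma}\label{cf}
We have $\rho:=\sigma x/x\in L$, and $\alpha_j\in B_{q^j-1}$ for all $j$.
\end{lemma}

\begin{proof}
Let $\Xi\in X(K)$ be the generic point, and let a superscript $(k)$ denote the
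$k$-th Frobenius twist. There are an effective divisor $V$ and a function $f$
on $X_H$, the Drinfeld divisor and the shtuka function, with
$\dv f=V^{(1)}-V+(\Xi)-(\infty)$; see \cite{T93} or \cite[\S7.11]{G}. Normalize
$f$ to have leading coefficient $1$ at $\infty$.

Let $d>2g$ and $i=d-g=\dim A_{<d}$. By Riemann--Roch there is a differential
$\omega\ne0$ on $X_{\Kb}$ with
\[
\dv\omega\ge(d-1)(\infty)-(\Xi)-\dots-(\Xi^{(i)}).
\]
Its residues $c_j$ at the $\Xi^{(j)}$ are not all zero, since $d-1>2g-2$. The
residue theorem for $a\omega$ shows that $\sum c_j\tau^j$ kills every
$a\in A_{<d}$, so it equals $ce_d$ with $c\ne0$. Taking $a\in A_{d+}$ instead
shows that the coefficient of $z^{d-1}dz$ in $\omega$ is $-c/x(d)$. Thus there
is exactly one such differential $\omega_d$ with leading coefficient $-1$, and
its residues are $x(d)\alpha_j(d)$.

It follows that $\omega_d'=\omega_d\,ff^{(1)}\cdots f^{(i)}$ is the only
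differential with leading coefficient $-1$ and divisor at least
$V^{(i+1)}-V+(g-2)(\infty)$. Let $V^*$ be the base change of $V$ along the
embedding $H\to L$, $b\mapsto(b^{q^{d-g+1}})_d$. Riemann--Roch on $X_L$ gives a
differential with leading coefficient $-1$ and divisor at least
$V^*-V+(g-2)(\infty)$. A nonzero element of $L$ is nonzero at all large $d$, so
this differential specializes to $\omega'_d$ for all large $d$. Hence
$\omega'_d$ is a combination of finitely many fixed differentials, with
coefficients in $L$.

Choose $k_0\ge1$ such that $f^{(k)}$ is a unit at $\Xi$ for all $k\ge k_0$,
and put $\Pi(d)=\prod_{k=k_0}^{i}f^{(k)}(\Xi)$. Then
$\sigma\Pi/\Pi\in L^\times$. Since
$f^{(k)}(\Xi^{(j)})=f^{(k-j)}(\Xi)^{q^j}$, we get
\[
x(d)\alpha_j(d)\,\Pi(d-j)^{q^j}
=\operatorname{Res}_{\Xi^{(j)}}\frac{\omega'_d}{ff^{(1)}\cdots f^{(k_0+j-1)}}.
\]
So $x\alpha_j\Pi^{q^j}\in L$. For $j=0$ this says $x\Pi\in L^\times$, and both
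assertions follow.
\end{proof}

\begin{lemma}\label{laurent}
\textup{(a)} The ring $\cF=L[x,x^{-1}]$ is a Laurent polynomial ring, and its
only $\sigma$-stable ideals are $0$ and $\cF$.

\textup{(b)} If $\rho\in L_m$, $b\in\cF_w$ and $\Delta b\in L_mx^w$, then
$b\in L_mx^w$.
\end{lemma}

\begin{proof}
(a) Suppose $x^w\in L$ for some $w\neq0$. As $L$ has transcendence degree one
over $\Kb$, the germs $x$ and $\alpha_1$ satisfy a nonzero polynomial relation.
By Lemma \ref{reduce} they satisfy a homogeneous one. This makes $u$ algebraic
over $\Kb$, which is false.

Now treat $x$ as an indeterminate with $\sigma x=\rho x$. In a nonzero
$\sigma$-stable ideal, choose a nonzero $b$ with the fewest terms, scaled to
have constant term $1$. Then $\Delta b$ has fewer terms, so it is zero. Each
term $\varphi x^w$ of $b$ thus defines a nonzero constant germ, which forces
$w=0$. So $b=1$. In particular, the map to germs has zero kernel.

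(b) The element $\varphi=b/x^w$ satisfies
$\varphi=\rho^w\sigma\varphi-\Delta b/x^w$. So if it lies in $L_n$ with $n>m$,
it lies in $L_{n-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{basis}(1) and (2)}\label{free}
The independence argument here is of the type used for nested sums in
difference algebra \cite{Ka, PS, AS}.

\emph{Constants of summation.} Let $b\in\cF_w$ with $\Delta b\in xC_{w-1}$. By
Lemma \ref{span}, $b=f-c$ with $f\in\cT_w$ and $c\in\Kb$. Since $b/x^w$ is
algebraic over $\Kb(u)$, there is a relation $\sum_{k=0}^nQ_kb^k=0$, with
$Q_k\in\Kb[x,\alpha_1]$ homogeneous of weight $W-kw$ and $Q_n\ne0$. Substitute
$b=f-c$. The component of weight $W-nw$ is $Q_n(-c)^n$, so $c=0$ by Lemma
\ref{reduce}. Thus $b\in B_w$.

Until the end of this proof, define $E_w$ as a complement of
$xC_{w-1}\cap\Delta\cF_w$ in $xC_{w-1}$. Every $c\in xC$ can then be written
$c=\pi(c)+\Delta b$, with $\pi(c)\in E=\bigoplus E_w$ and $b\in B$ without
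constant term. The letters are $\Kb$-linearly independent modulo $\Delta\cF$.

\emph{Spanning.} Extend $I$ multilinearly to entries in $xC$. Let $N_r$ be the
$B$-span of the $I(\eps)$ for words of length at most $r$. For
$\eps=(\eps_1,\eps')$, summation by parts gives
\[
\Sigma\bigl(\Delta b\cdot I(\eps)\bigr)
=bI(\eps)-\Sigma\bigl(\sigma b\cdot\eps_1I(\eps')\bigr),
\]
and for the empty word the last term is absent. For $b$ as above,
$\sigma b\cdot\eps_1\in xC$. Induction on the length $r$ of $\eps$ therefore
gives
\begin{equation}\label{parts}
\Sigma\bigl(cI(\eps)\bigr)\equiv I(\pi(c),\eps)\bmod N_r\qquad(c\in xC).
\end{equation}
By Lemma \ref{span} and induction on the weight, the $I(\eps)$ span $\cT$ over
$B$, and hence $\cT[x]$ over $C$. Iterating \eqref{parts} also gives
\begin{equation}\label{top}
I(c_1,\dots,c_r)\equiv I(\pi(c_1),\dots,\pi(c_r))\bmod N_{r-1}.
\end{equation}

\emph{Independence.} Take the free $\cF$-module on symbols $[\eps]$, with
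$\sigma$ acting semilinearly by $\sigma[\emptyset]=[\emptyset]$ and
$\sigma[\eps]=[\eps]+\eps_1[\eps']$. We claim that
\begin{equation}\label{simple}
\text{every nonzero $\sigma$-stable submodule contains }[\emptyset].
\end{equation}
Well-order the words, with shorter words first. Let $\eps$, of length $r$, be
the least leading word of a nonzero element of the submodule. The
corresponding leading coefficients form, with $0$, a $\sigma$-stable ideal. So
the submodule contains $f=\sum_{\gamma\le\eps}f_\gamma[\gamma]$ with
$f_\eps=1$. By minimality $\Delta f=0$, that is,
\[
\Delta f_\gamma+\sum_{\text{letters }l}l\,\sigma f_{(l,\gamma)}=0
\quad\text{for all }\gamma.
\]
For $\gamma$ of length $r$, this says $f_\gamma\in\Kb$. If $r>0$, the equation
for $\gamma=\eps'$ contradicts the independence of the letters modulo
$\Delta\cF$. This proves \eqref{simple}.

Applied to the kernel of $[\eps]\mapsto I(\eps)$, it shows that the $I(\eps)$
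are linearly independent over $\cF$, which proves (2). Finally, if $b\in B_w$,
then $\Delta b$ lies in both $\cF$ and $x\cT[x]=\bigoplus xC\,I(\eps)$, hence in
$xC$. This completes (1), and shows that the two definitions of $E_w$
agree. \qed

\subsection{Proof of Theorem \ref{basis}(3)}
We use Mahler's method, which Denis \cite{D} applied to periods in
characteristic $p$; see also \cite{Fe}. As in the proof of Adamczewski and
Faverjon \cite{AF}, we work with the relations that hold along a whole orbit.
Fix $W$, and let $\Lambda$ be the ring of germs generated over $L$ by
$x^{\pm1}$ and the finitely many $I(\eps)$ with $|\eps|\le W$.

\begin{lemma}\label{domain}
The ring $\Lambda\otimes_L\cO$ is a domain.
\end{lemma}

\begin{proof}
The ring $\Lambda$ is reduced and $\sigma$ is an automorphism of it. So the
ideal of its singular locus is nonzero and $\sigma$-stable, and by
\eqref{simple} it contains $1$. As $L$ is perfect, $\Lambda$ is smooth over
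$L$. Hence $\Lambda\otimes\cO$ is a finite product of domains, and it remains
to examine its idempotents.

The elements $\pi(l^p)$, for $l$ a letter, are linearly independent over $\Kb$.
Otherwise some nonzero $c\in\Kb E_w$ has $c^p=\Delta b$ with $b\in\cF_{pw}$.
Then $b^{1/p}\in\cF_w$ and $c=\Delta(b^{1/p})$, which is impossible.

Write an idempotent as $f=\sum f_\eps I(\eps)$, with $f_\eps$ in the domain
$\cF\otimes_L\cO$. Suppose its longest words have length $r\ge1$, and let $w$
be their largest weight. We have $I(\eps)^p=I(\eps_1^p,\dots,\eps_r^p)$. By
\eqref{top} and the independence just proved, $f^p$ involves a word of length
$r$ and weight $pw$. This contradicts $f^p=f$. So $f\in\cF\otimes\cO$, and $f$
is $0$ or $1$.
\end{proof}

\begin{lemma}\label{mahler}
The germs $x^nI(\eps)$, $n\in\Z$, are linearly independent over $\cO$.
\end{lemma}

\begin{proof}
Otherwise, for some $W$, the map from $\Lambda\otimes_L\cO$ to germs kills a
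nonzero element. Choose $k\supset H$ and $m$ so that this element has
coefficients in $\cO'=\cO_{k,m}$. Let $L'\subset\cO'$ be the field of quotients
of the germs \eqref{Ffun} with $a_i\in k$. After enlarging $k$ and $m$, the
ideal of relations between the generators of $\Lambda$ is defined over $L'$.
If $\Lambda'$ is the $L'$-algebra they generate, then
$\Lambda'\otimes_{L'}\cO'$ is a domain by Lemma \ref{domain}. Its image in the
ring of germs therefore has smaller Krull dimension.

Let $R$ and $R'$ be the dimensions, over $L'$ and $\cO'$ respectively, of the
spaces of germs spanned by the monomials of degree at most $n$ in the
generators. The drop in dimension implies that $R/R'\to\infty$ as
$n\to\infty$. We show that $R/R'$ is bounded.

For $a\in k$, let $h(a)$ be the degree of its polar divisor. Let $\val$ be the
normalized valuation of $k$ induced by $k\subset\overline{K_\infty}$. Then
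$|\val a|\le h(a)$ for $a\ne0$. Every $f\in\Lambda'$ satisfies
$h(f(d))=O(q^d)$. This is clear for $f\in L'$. For the generators, note that
the monics of degree at most $d$ all divide the ideal
$\prod_{\mathfrak p}\mathfrak p^{\lfloor d/\deg\mathfrak p\rfloor}$, whose
degree is at most $\sum_{i\le d}\#X(\F_{q^i})=O(q^d)$.

Fix $n$. Choose a basis $f_1,\dots,f_R$ of the first space such that
$f_1,\dots,f_{R'}$ is a basis of the second, and write
$f_i=\sum_{j\le R'}\varphi_{ij}(Z_m)f_j$. Below, $c$ denotes constants
independent of $N$ and $d$. For large $N$, linear algebra gives
$Q_1,\dots,Q_R\in k[Z]$ of degree less than $N$, not all zero, such that each of
the $R'$ series $\sum_iQ_i\varphi_{ij}$ has order at least $NR/R'-c$. The germ
$f=\sum_iQ_i(Z_m)f_i$ is nonzero, because $Z_m\in L'$. As $d\to\infty$,
\begin{align*}
\val f(d)&\ge(NR/R'-c)\,q^{d-m}-O_N(1),\\
h(f(d))&\le(Nh(z)+c)\,q^{d-m}+O_N(1).
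\end{align*}
Compare these for the infinitely many $d$ with $f(d)\ne0$, and then let
$N\to\infty$. We get $R/R'\le h(z)$, a contradiction.
\end{proof}

By \eqref{size}, each nonzero $f\in\cO x^w$ has an order, defined by
$-\deg f(d)=q^d\ord f+O(1)$. We have $\ord x=q^{1-g}/(q-1)$ and
$\ord\cO^\times=\Z[1/p]$.

We claim that if $w\geq0$ and $\ord f>0$, then the tail
$\sum_{n\ge0}\sigma^nf$ lies in $\cO x^w$ and has the same order. For suitable
$k$ and $m$, the germs $f/x^w$ and $\rho$ are given by series $aZ^i\varphi_1$
and $a'Z^j\varphi_2$, with $\varphi_1,\varphi_2\in1+Zk[[Z]]$. On a small disc,
$\varphi_1$ and $\varphi_2$ have Gauss norm $1$, and this persists under
$\sigma:Z\mapsto Z^q$. So $\sigma^nf/x^w$ is $a(a')^{wn}Z^{i_n}$ times a series
of norm $1$, where $i_n=q^m(q^n\ord f-w\ord x)$. Since $i_n$ grows
exponentially, the sum converges both formally and in the Gauss norm. This
proves the claim.

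The letters have positive order, since elements of $C$ are bounded. Applying
the claim repeatedly, we see that
\[
J(\eps)(d)=\sum_{d_1>\dots>d_r\ge d}\eps_1(d_1)\cdots\eps_r(d_r)
\]
defines a germ in $\cO x^{|\eps|}$. Splitting each series at $d$ gives the
identities of germs
\begin{align*}
\zeta[\eps]&=\sum_{i=0}^rJ(\eps_1,\dots,\eps_i)\,I(\eps_{i+1},\dots,\eps_r),\\
\zeta(q-1)&=-\alpha_1+\sum_{n\ge0}\sigma^n(x^{q-1})=\varphi\,x^{q-1},
\qquad\varphi\in\cO^\times.
\end{align*}
Substitute them in a nontrivial relation
$\sum c_{n,\eps}\zeta(q-1)^n\zeta[\eps]=0$ over $\Kb$. If $\eps$ is a longest
word that occurs, the coefficient of $x^{n(q-1)}I(\eps)$ is
$c_{n,\eps}\varphi^n$. This contradicts Lemma \ref{mahler}.

Finally, let $b\in B_w$ have a nonzero limit. Then $\ord b=0$, which forces
$w=n(q-1)$ for an integer $n$. The quotient $b/\alpha_1^n$ is a $K$-valued
element of $L$ of order zero, so its limit lies in $H$. As
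$\alpha_1^n\in B_{n(q-1)}$, the assertion on $P_w$ follows. Taking limits in
part (2) now gives the decomposition of $\cZ_w$. \qed

\subsection{Proof of Theorem \ref{dim}}
By Theorem \ref{basis}(1), $E(T)=T\,C(T)-B(T)+1$. So the words have generating
series $1/(B(T)-T\,C(T))$, and Theorem \ref{basis}(3) gives both formulas. They
agree when $H=K$. Since $P$ is a quotient of $B$, rationality follows once $B$
and $C$ are finitely generated. To prove this we extend scalars to $\Kb$,
keeping the notation.

\emph{A shift identity.} Put $x_k=\sigma^{-k}x$ and $e=\sum\alpha_j\tau^j$, a
twisted power series over $\cF$. By \eqref{gen},
\[
e=U_k\cdot\sigma^{-k}e,\qquad U_k=(1-x_1^{q-1}\tau)\cdots(1-x_k^{q-1}\tau).
\]
For $m>2g$, choose $a\in A_{m+}$. The polynomial $e_da-ae_d$ kills $A_{<d-m}$,
so it is right divisible by $e_{d-m}$. Comparing degrees, we get
\begin{equation}\label{delta}
\delta:=(ea-ae)(\sigma^{-m}e)^{-1}=\delta_1\tau+\dots+\delta_m\tau^m.
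\end{equation}
If $\xi\in A_{(d-m)+}$, then $e_d(a\xi)=1/x(d)$, $e_d(\xi)=0$ and
$e_{d-m}(\xi)=1/x(d-m)$. Therefore
\begin{equation}\label{shift}
x_m^{q^m}=x\sum_{l=1}^m\delta_l\,x_m^{q^m-q^l}.
\end{equation}
For $A=\F_q[\theta]$ and $a=\theta$, this is Thakur's identity
$S_{d-1}(q)=(\theta-\theta^q)S_d(1,q-1)$ \cite{T09}, the first of the
degree-shifting identities used in \cite[\S5]{LT14}. We use \eqref{shift} to
control poles.

\emph{Valuations.} For $y\in Y(\Kb)$, extend $\ord_y$ to a Gauss valuation
$\nu_y$ on $\cF$ by choosing a real value for $\nu_y(x)$. By \eqref{ordF},
\begin{equation}\label{steps}
\nu_y(x_{k-1})-\nu_y(x_k)=q^{-k}\ord_{F^{-k}y}(\rho).
\end{equation}
So $\nu_y(x_k)$ converges, and we make the choice for which
$\inf_{k\ge0}\nu_y(x_k)=0$. If this infimum is not attained, then the limit is
$0$ and infinitely many of the differences \eqref{steps} are nonzero. In that
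case $y$ lies in a finite $F$-orbit that meets the support of $\dv\rho$.

\begin{lemma}\label{val}
\textup{(a)} We have $\nu_y\ge0$ on $\sigma^{-k}C$, for all $k\ge0$.

\textup{(b)} We have $\nu_y(x)=0$ for all but finitely many $y$.

\textup{(c)} If $\nu_y(\alpha_j)>0$ for all $j\ge1$, then $\nu_y(x)=0$ and
$\nu_y(x_1)>0$.
\end{lemma}

\begin{proof}
Write $\nu=\nu_y$.

(a) We use induction on the weight, and it suffices to treat $b\in B_w$. Write
$\sigma^{-k}b=\sigma^{-N}b+\sum_{l=k+1}^N\sigma^{-l}\Delta b$. The terms of
the sum have $\nu\ge0$, as $\Delta b\in xC_{w-1}$. Also
$\nu(\sigma^{-N}b)\ge q^{-N}\ord_{F^{-N}y}(b/x^w)$, and this bound tends to $0$
as $N\to\infty$.

Now (a), \eqref{delta} and \eqref{shift} give
\begin{equation}\label{ineq}
q^m\nu(x_m)\ge\nu(x)+\min_{1\le j\le m}\nu(\alpha_j)\qquad(m>2g).
\end{equation}

(b) If $\nu(x)>0$, then $\nu(x_m)>0$ for all $m>2g$. So either $y$ is a zero
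of $x/x_k$ for some $k\le2g$, or the infimum is not attained. Each case allows
only finitely many $y$.

(c) Reduce the ring $\{\nu\ge0\}$ modulo $\{\nu>0\}$. The quotient is a domain
containing $\Kb$. There $e$ becomes $1$, and $x_m$ becomes $0$ for $m>2g$, by
\eqref{ineq}. So all the $U_k$ with $k\ge2g$ have the same image $U$, and
$\sigma^{-k}e$ has image $U^{-1}$. Apply $\sigma^{-2g}$ to \eqref{delta} and
reduce. We get $aU=U(a+\delta')$, for a polynomial $\delta'$ without constant
term. Comparing degrees gives $\delta'=0$. Since $a$ is transcendental over
$\F_q$, the equation $aU=Ua$ forces $U=1$. Thus $\nu(x_k)>0$ for every
$k\ge1$.

If also $\nu(x)>0$, the infimum is not attained. Choose $m>2g$ with $F^my=y$.
Summing \eqref{steps} gives $\nu(x_m)=q^{-m}\nu(x)$, which contradicts
\eqref{ineq}.
\end{proof}

\emph{The ring $C$.} By (b) and (c) there is $n\geq1$ such that, at each $y$,
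one of $x,\alpha_1,\dots,\alpha_n$ has valuation $0$. Put
$C_*=\Kb[x,\alpha_1,\dots,\alpha_n]$. Then, for $w\geq0$,
\begin{equation}\label{int}
f\in\cF_w\text{ is integral over }C_*\text{ if }\nu_y(f)\ge0\text{ for all }y.
\end{equation}
Indeed, for sufficiently divisible $N$, the functions $1$ and
$\alpha_j^{N/(q^j-1)}/x^N$, $j\le n$, span a base point free system in the
Riemann--Roch space $\cL(D)$ on $Y$, where $D=\sum_yN\nu_y(x)(y)$. The ring
$\bigoplus_w\cL(wD)$ is finite over the subring generated by such a system,
and $(f/x^w)^N\in\cL(wD)$.

So $C$ is integral over $C_*$. By Lemma \ref{laurent}(b) and induction, $C$
lies in a fixed field $L_m(x)$, which is finite over $\Kb(x,\alpha_1)$. By
finiteness of integral closure, $C$ is a finite $C_*$-module. In particular it
is finitely generated, of dimension two.

\emph{The ring $B$.} We need one more fact.

\begin{lemma}\label{past}
Some $p$-power of $x_1^{q-1}$ lies in $\Kb(\alpha_1,\alpha_2,\dots)$.
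\end{lemma}

\begin{proof}
Let $\kappa\subset\Omega$ be the perfect closures of this field and of $L(x)$.
Take $m$, $a$, $\delta$ as in \eqref{delta}. The series $\Phi=eae^{-1}$ has
coefficients in $\kappa$, and $\Phi U_m=aU_m+\delta$. The polynomials
$U\in\Omega\{\tau\}$ for which $\Phi U$ is a polynomial form a right ideal. It
has a generator $U'$, since $\Omega$ is perfect. If $U_m=U'U''$, then $U''$ is
a separable right factor of both $U_m$ and $\delta$.

For large $d$, the roots of $U_m(d)$ are the $e_{d-m}(\xi)$ with
$\xi\in A_{<d}$. Such a root is killed by $\delta(d)$ only if
$a\xi\in A_{<d}$, and then the root is zero. So the resultant of $U_m(Z)/Z$ and
$\delta(Z)$ is nonzero, and $U''$ is a scalar.

Thus $U_m$ is the only $U=1+c_1\tau+\dots+c_m\tau^m$ over $\Omega$ with
$\deg_\tau\Phi U\le m$. After taking $q$-power roots, these conditions are
linear equations over $\kappa$ in the unknowns $c_i^{1/q^i}$. Hence $U_m$, and
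so $\sigma^{-m}e$, has coefficients in $\kappa$. That is,
$\sigma^{-m}\kappa\subset\kappa$ for all $m>2g$.

In particular $\kappa$ contains $\sigma^{-m-1}\Kb(x^{q-1},\alpha_1)$, so
$[\Omega:\kappa]$ is finite. As $\sigma$ is an automorphism of $\Omega$, the
inclusions are equalities. Using $m$ and $m+1$, we get $\sigma\kappa=\kappa$.
So $x_1^{q-1}=\sigma^{-1}\alpha_1-\alpha_1\in\kappa$.
\end{proof}

The normalization $\widetilde C$ of $C$ is a finite graded $C$-module. Choose a
homogeneous $c\ne0$ in $C$ with $c\widetilde C\subset xC$. For each of the
finitely many $y$ with $\nu_y(c)>0$, define $b_y$ as follows. If
$\nu_y(\alpha_j)=0$ for some $j\ge1$, take $b_y=x_1^{q^j-1}-\lambda\alpha_j$,
with $\lambda\in\Kb$ chosen so that $\nu_y(b_y)>0$. Otherwise take $b_y=1$; in
this case $\nu_y(x_1)>0$ by Lemma \ref{val}(c). Put
\[
b=\Bigl(x_1^{q-1}\prod_yb_y\Bigr)^{p^N}.
\]
For large $N$, Lemma \ref{past} and \eqref{int} give $b/c\in\widetilde C$, so
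$b\in xC$. Also $\sigma b\in xC$, because $\sigma x_1=x$ and
$\sigma\alpha_j\in C$. Hence $b\in B$, by Theorem \ref{basis}(1).

Enlarge $n$ so that $b$ involves only $x_1,\alpha_1,\dots,\alpha_n$. The ring
$\sigma^{-1}C$ is finite over $\sigma^{-1}C_*$, which equals
$\Kb[x_1,\alpha_1,\dots,\alpha_n]$ by \eqref{gen}. As $b$ is a monic polynomial
in $x_1$, the ring $\sigma^{-1}C$ is finite over
$B_*=\Kb[b,\alpha_1,\dots,\alpha_n]$. Since
$B_*\subset B\subset\sigma^{-1}C$, the ring $B$ is finitely generated, of
dimension two. \qed

\subsection{Proof of Theorem \ref{rel}}
Choose finitely many homogeneous generators $b_i$ of $B$ over $K$. Write
$\Delta b_i=xQ_i$, where $Q_i$ is a polynomial in $x$ and the generators of
lower weight. Define lifts $\mathbf b_i=\Sigma(\bx Q_i(\bx,\mathbf b))\in\cQ$
inductively. Let $\mathbf B$ be the algebra they generate, and let
$\mathbf C=\mathbf B[\bx]$. Then $\Delta\mathbf B\subset\bx\mathbf C$. Let
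$\mathcal R$ and $\mathcal R'$ be finite homogeneous generating sets of the
kernels of $\mathbf C\to C$ and $\mathbf B\to P$. The resulting ideal
$\mathfrak a$ maps to zero in $\cT[x]$.

Lift the letters to $\bx\mathbf C$. Since $C$ is a domain, the lifted letters
and $\Delta\mathbf B$ span $\bx\mathbf C$ modulo $\bx\mathfrak a$. So the
spanning argument of \S\ref{free} works modulo $\mathfrak a$. It shows that the
lifted $I(\eps)$ span $\cQ/(\mathfrak a\cap\cQ)$ over $\mathbf B$, and
$\cQ[\bx]/\mathfrak a$ over $\mathbf C$. Parts (2) and (3) of Theorem
\ref{basis} now give the two assertions. \qed

\subsection{Proof of Theorem \ref{ell}}
Here $H=K$ and $Y=X$. We work over $\Kb$, with coordinates $(t,v)$ on $X$ and
$\Xi=(\theta,\eta)$. A function on $X$ gives a germ by evaluation at $F^d\Xi$.
Write $\alpha=\alpha_1=ux$. The formulas for $S_d(1)$ and $S_{<d}(1)$ in
\cite[Theorem 3.5(i), (ii)]{LT20} (in whose notation $g+F_1=1$) say that
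\[
\frac{\sigma\alpha}{x}=u+1=\frac{N}{t+\theta^2},\qquad
N=v+\eta+\theta t+\theta.
\]
In particular $\rho=(u+1)/\sigma u\in L_0$. We have
$N(N+1)=(t+\theta^2)(t^2+\theta+1)$ and $N(F\Xi)=1$. So $N$ has a double zero
$r$, and $o:=Fr=(\theta+1,\eta+\theta+1)$. With $D=(F\Xi)+(\infty)$,
substitution gives
\[
\dv(u+1)=2(r)-D,\qquad\dv u=(\Xi)+(o)-D.
\]
The derivation $\partial=d/dt$ is translation invariant and kills
$\sigma L_0$. The function $1/(u+1)\in\cL(2r)$ is an affine function of a
translate of $t$, so $\partial u$ is a constant times $(u+1)^2$. Consider the
graded ring $C'$ with
\[
C'_w=\{\psi x^w:\psi\in\cL(wD),\ (\partial\psi)(r)=0\}.
\]
It contains $x$ and $\alpha$, and $\dim C'_w=2w-1$ for $w\ge2$.

We claim that the $b\in\cF_w$ with $\Delta b\in xC'_{w-1}$ are exactly the
$\varphi\alpha^w$ with
\begin{equation}\label{cond}
\varphi\in\cL(wo),\qquad\varphi(F\Xi)=\varphi(F^2\Xi),\qquad
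(\partial\varphi)(r)=0.
\end{equation}
Given such a $b$, the function $\varphi=b/\alpha^w$ lies in $L_0$ by Lemma
\ref{laurent}(b). Let $G$ be the least effective divisor with
$\varphi\in\cL(wo+G)$. Then
\[
\sigma\varphi=\Bigl(\frac u{u+1}\Bigr)^w
\Bigl(\varphi+\frac{\Delta b}{\alpha^w}\Bigr)\in\cL(2wr+G).
\]
So $F^*G\le G$, and $G=0$. Next, for any $\varphi\in\cL(wo)$, both terms of
\[
\Delta(\varphi\alpha^w)/x^w=(u+1)^w\sigma\varphi-u^w\varphi
\]
lie in $\cL(wD)$. The difference lies in $\cL((w-1)D)$ exactly when
$\sigma\varphi=\varphi$ at $\infty$ and at $F\Xi$, and at $\infty$ this always
holds. At $r$, the two terms have derivatives $0$ and $(\partial\varphi)(r)$.
This proves the claim, and shows that these $b$ lie in $C'$. By Theorem
\ref{basis}(1) and induction, $C\subset C'$.

If $\alpha_2$ were in $\Kb(x,\alpha)$, then $\alpha_2/x^3\in\cL(3D)$ would be a
polynomial in $u$, so $\alpha_2$ would be a cubic form in $x,\alpha$. By Lemma
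\ref{reduce} we may evaluate at $d=1$, where $(x,\alpha,\alpha_2)=(0,1,0)$. So
the form would be divisible by $x$, and $\alpha_2$ would tend to zero. But
$\alpha_2(d)=\sum_{d>d_1>d_2}x(d_1)x(d_2)^2$ has the unique largest term
$x(2)$. Therefore the sum $\Kb[x,\alpha]+\alpha_2\Kb[x,\alpha]\subset C$ is
direct. Counting dimensions gives $C=C'$ and
\[
C(T)=(1+T^3)/(1-T)^2.
\]

So $B_w$ is given by \eqref{cond}. In the group $X(\Kb)$ we have $2r=F\Xi$ and
$2o=F^2\Xi$. Since $F\Xi+F^2\Xi\ne2o$, only constants satisfy \eqref{cond} when
$w\le2$. The divisor $4(o)-2(r)-(F\Xi)-(F^2\Xi)$ has sum $(F-2)F\Xi$, which is
nonzero because $\Xi$ is generic. By Riemann--Roch, the two linear conditions in
\eqref{cond} are therefore independent for $w\ge4$, and then $\dim B_w=w-2$.
Finally $\dim B_3=2$, since $\alpha^3,\alpha_2\in B_3$ and
$\alpha B_3\subset B_4$. Thus
\[
(1-T)B(T)=\frac1{1-T}-T-T^2-T^4,
\]
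and Theorem \ref{dim} gives the formula. \qed

\medskip
{\bf Remark.} As a check, take $A=\F_q[\theta]$ and $t(d)=\theta^{q^d}$. Then
$x_1/x=\theta-t$, and \eqref{shift} reads $x_1^q=(\theta^q-\theta)x\alpha_1$.
We have $\nu_y(x)=0$ for finite $y$, and $\nu_\infty(\alpha_1)=0$. Also
$\rho\in L_{-1}=\Kb(u)$. So \eqref{int} and Lemma \ref{laurent}(b) give
$C=K[x,\alpha_1]$. Then $B\subset C\cap\sigma^{-1}C=K[x_1^q,\alpha_1]$, with
equality by Theorem \ref{basis}(1). Theorem \ref{dim} now recovers
\eqref{todd}.

\section{Data}

The table is obtained by expanding the series proved above for the curve of
Theorem \ref{ell}. The last row gives the dimensions in genus zero for
comparison.

\begin{center}
\begin{tabular}{l*{8}{r}}\toprule
weight $w$ &1&2&3&4&5&6&7&8\\ \midrule
number of tuples &1&2&4&8&16&32&64&128\\
$\dim B_w$ &1&1&2&2&3&4&5&6\\
$\dim C_w$ &2&3&5&7&9&11&13&15\\
number of letters &0&1&1&3&4&5&6&7\\
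$\dim\cT_w$ &1&2&4&8&16&31&60&116\\
$\dim\cZ_w$ &1&2&3&7&13&26&49&96\\ \midrule
$\dim\cZ_w$ for $\F_2[\theta]$ &1&1&2&3&5&8&13&21\\ \bottomrule
\end{tabular}
\end{center}

\medskip
Thus the relation $(\theta^2+\theta+1)\zeta(1,2)=\zeta(3)$ of \cite{LT20} is,
up to scalars, the only one in weight $3$. Since
$\dim\cT[x]_w=\dim\cT_{w+1}$ and $\dim\cQ[\bx]_w=2^w$, the ideal $\mathfrak a$
begins in weight $5$. This agrees with the finding of \cite{LT20} that there is
no identity between two consecutive degrees in weight $3$.

\end{document}
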